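\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\em #1:}}{\hfill$\Box$\medskip}
\def\remark{\refstepcounter{theo}\medskip\noindent{\bf Remark \thetheo.} }
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\O{{\cal O}}\def\eps{\varepsilon}
\def\Var{{\rm Var}\,}\def\Cov{{\rm Cov}}
\def\la{\langle}\def\ra{\rangle}
\def\lla{\langle\!\langle}\def\rra{\rangle\!\rangle}
\def\tn{|\!|\!|}
\title{Heat conduction in chains of anharmonic oscillators: failure of Fourier's law and damping of sound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: We first study a chain of particles in $\R^d$, $d\ge2$, linked by anharmonic central forces and kept under tension. The bulk dynamics is Hamiltonian, and neither the temperature nor the anharmonicity is assumed small. We prove that the Green--Kubo conductivity, cut off at time $t$, grows at least like $t^{1/3}$, and that Fourier's law fails in linear response when the ends are coupled to two heat baths. A second part treats the scalar Fermi--Pasta--Ulam chain. There the conductivity and the viscosity are never both $\O(t^{1/4})$, and the conductivity is infinite unless the stress has a Drude weight. For genuinely nonlinear sound, we also bound the width of the sound peak from below with the Kardar--Parisi--Zhang exponent $3/2$.

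\tableofcontents

\section{Introduction and statement of the main result}

This paper concerns the transport of heat by a long chain of anharmonic oscillators, as described by the Kramers--Fokker--Planck type operator
\begin{equation}\label{P}
P=X+\gamma\sum_{i\in\{0,N\}}(-T\partial_{p_i}+p_i)\cdot\partial_{p_i},\qquad \gamma,T>0,
\end{equation}
\begin{equation}\label{X}
X=\sum_{j=1}^N(p_j-p_{j-1})\cdot\partial_{r_j}+\sum_{j=0}^N(F_{j+1}-F_j)\cdot\partial_{p_j}.
\end{equation}
Here $p_j\in\R^d$ is the momentum of particle $j$, and $r_j\in\R^d$ is the bond joining particles $j-1$ and $j$. The two end particles are coupled to heat baths and pulled apart by a constant force $\tau\in\R$ along the first basis vector ${\bf e}$. Accordingly
$$
F_j=\nabla V(r_j)-\tau{\bf e}\quad(1\le j\le N),\qquad F_0=F_{N+1}=0.
$$
We assume that $V\in C^\infty(\R^d;\R)$ and
\begin{equation}\label{V}
V(r)/|r|\to+\infty\ \hbox{ as }|r|\to\infty,\qquad \partial^\alpha V\ \hbox{has at most polynomial growth for each }\alpha.
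\end{equation}
The operator acts on densities relative to the Gibbs measure
$$
\mu=Z^{-1}e^{-H/T}dr\,dp,\qquad H=\sum_j\frac{|p_j|^2}{2}+\sum_j\big(V(r_j)-\tau{\bf e}\cdot r_j\big).
$$
We write $\la\cdot\ra$ for the expectation under $\mu$, and $\la\cdot,\cdot\ra$, $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$. We also consider the {\em periodic chain}, where $j\in\Z/N\Z$, there are no baths, and $P=X$.

\medskip
H\'erau, Hitrik and Sj\"ostrand \cite{HHS} determined the rate of return to equilibrium at low temperature for operators of this kind, including a chain of two oscillators with baths at equal temperatures. They left open the case of long chains and different temperatures. For chains of fixed length, steady states were constructed in \cite{EPR,EH}; see \cite{GLM} for a recent review. The question behind these models is how the heat current depends on the length, and whether it obeys Fourier's law \cite{BLR}.

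Simulations \cite{LLP,WL} and hydrodynamic arguments \cite{NR,vB,Sp} indicate that it does not when momentum is conserved. The Green--Kubo integral is predicted to diverge, like $t^{1/3}$ for a generic scalar chain. Anomalous conduction is known for the harmonic chain \cite{RLL} and for other chains with extra conservation laws, through Mazur's inequality \cite{Ma}. It is also known for harmonic and exponential interactions with a conservative noise in the bulk \cite{BBO,BG}. For general deterministic chains, the divergence found in \cite{PC} comes from a convective term, which is subtracted below. Quadratic conserved quantities give finite positive lower bounds on transport coefficients \cite{Pr,Do}, and Doyon \cite{Do} derived superdiffusive exponents from clustering hypotheses on the dynamics. We know of no earlier unconditional proof of divergence for a general class of anharmonic Hamiltonian chains.

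\medskip
The total heat current is
$$
J=\sum_{j=0}^{N-1}J_j,\qquad J_j=-p_j\cdot F_{j+1}.
$$
For $t>0$ we put
\begin{equation}\label{kappa}
\psi=(t^{-1}+P)^{-1}J,\qquad \kappa_N(t)=\frac{\la\psi,J\ra}{NT^2},\qquad {\cal E}_N(t)=\frac{\|\psi\|^2}{2N^3T^4}.
\end{equation}
Section 2 explains the meaning of these quantities. Give the baths the temperatures $T\pm\delta/2$, start from local equilibrium with a linear profile, and average over times of order $t$. To leading order in $\delta$, the current per bond is then $\kappa_N(t)\delta/N$, and the entropy per site relative to local equilibrium is ${\cal E}_N(t)\delta^2$.

For the periodic chain we write $\kappa_N^{\rm per}(t)$. By section 4 it has a limit as $N\to\infty$, the Green--Kubo integral of the infinite chain:
\begin{equation}\label{GK}
\kappa(t)=\frac1{T^2}\int_0^\infty e^{-s/t}\sum_{j\in\Z}\la J_j(s)J_0\ra\,ds .
\end{equation}

Our main theorem reads as follows.

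\begin{theo}\label{main}
Let $d\ge2$, let $V$ satisfy {\rm(\ref{V})} and depend only on $|r|$, and let $\tau\ne0$. For all $T,\gamma>0$ there is $C>0$ such that
\begin{equation}\label{m1}
\kappa_N^{\rm per}(t)\ge \frac{t^{1/3}}{C},\qquad 1\le t\le (N/4)^{3/2}.
\end{equation}
In particular $\kappa(t)\ge t^{1/3}/C$ for all $t\ge1$. For the chain between heat baths and all $N\ge1$,
\begin{eqnarray}
\kappa_N(t)&\ge&\frac1C\min\big(t,\,N^2/t\big)^{1/3},\qquad t\ge1,\label{m2}\\
\kappa_N(t)&\ge&\frac1C\max\big(1,\,{\cal E}_N(t)^{-1/2}\big),\qquad t\ge N.\label{m3}
\end{eqnarray}
\end{theo}

Examples are $V=|r|^2/2+|r|^4/4$ and $V=(|r|^2-1)^2$. No ergodic hypothesis is made.

Fourier's law with conductivity $\kappa_*<\infty$ would give $\kappa_N(\theta N^2)\to\kappa_*$ for every $\theta>0$. By (\ref{m2}) this forces $\kappa_*\ge\theta^{-1/3}/C$ for every $\theta$, which is impossible. The bound (\ref{m3}) is uniform as $t\to\infty$, so it applies to the linear response of the steady state whenever that exists. It shows that the steady conductivity stays away from zero. It also shows that the two assertions of the stationary Fourier law, a bounded conductivity and local equilibrium with a linear profile (${\cal E}_N\to0$), are incompatible. We do not prove that the steady conductivity itself tends to infinity, and we do not claim that $1/3$ is optimal for these chains.

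\medskip
Section 2 bounds the conductivity from below in terms of a test function, as in \cite{Ma,LQSY}. In section 3 we construct the test function and prove Theorem \ref{main}. Its leading term is quadratic, as in \cite{Pr,Do}, and measures the energy flux of long transverse waves. We add a cubic correction, as was done at low temperature in \cite{MBC}. The new point is that conservation of angular momentum provides this correction explicitly at every temperature.

Sections 4--6 form a second part, on the scalar chain $d=1$, which has no transverse waves. Section 4 studies its sound mode. In section 5 we prove that the larger of the growth exponents of the conductivity and the viscosity is at least $2-\sqrt3>1/4$. We also prove that $\kappa(t)\to\infty$ unless the viscosity grows linearly in $t$. In section 6 we bound the width of the sound peak from below, with the exponent predicted in \cite{vB,Sp}. Constants may depend on $V,d,T,\tau,\gamma$ and on fixed cutoff functions, but never on $N$.

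\section{Linear response and an a priori estimate}

Here we make (\ref{kappa}) precise and reduce lower bounds on $\kappa_N$ to computations in the product measure $\mu$. Let ${\cal A}$ be the algebra of smooth real functions all of whose derivatives have at most polynomial growth. By (\ref{V}) it is contained in every $L^q(\mu)$, $q<\infty$. Put $\rho_j=r_j-\la r_j\ra$. Integration by parts gives, for $f\in{\cal A}$,
\begin{equation}\label{ibp}
\la F_jf\ra=T\la\partial_{r_j}f\ra,\qquad \la p_jf\ra=T\la\partial_{p_j}f\ra .
\end{equation}
In particular $\rho_j$, $p_j$ and $F_j$ are centered.

The vector field $X$ is divergence free and $XH=0$, so it is skew-symmetric in $L^2(\mu)$. Hence, for $u\in C_0^\infty$,
\begin{equation}\label{acc}
\la Pu,u\ra=\gamma T\sum_{i\in\{0,N\}}\|\partial_{p_i}u\|^2 .
\end{equation}
The closure of $P$, again written $P$, is m-accretive, by the usual cutoff argument (compare \cite{HN}). Indeed, suppose that $u\in L^2(\mu)$ and $(1+P^*)u=0$ in distributions. By Friedrichs' lemma the mollifications $u_\eta$ satisfy $(1+P^*)u_\eta\to0$ in $L^2_{\rm loc}$. Pair this with $\chi_n^2u_\eta$, where $\chi_n=\chi(H/n)$ and $\chi\in C_0^\infty(\R)$ equals $1$ near $0$. Since $X\chi_n=0$, we get in the limit $\eta\to0$
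$$
\|\chi_nu\|^2\le\gamma T\sum_i\|u\,\partial_{p_i}\chi_n\|^2=\O(1/n),
$$
so $u=0$. Thus $\psi$ is well defined, and (\ref{acc}) extends to the domain of $P$. In the periodic case the same holds with the terms in $\gamma$ omitted.

\medskip
To interpret $\psi$, let $h_j$ be the centered version of $|p_j|^2/2+V(r_j)-\tau{\bf e}\cdot r_j$, with only the first term when $j=0$ in the chain with baths. Then $Xh_j=J_{j-1}-J_j$, where $J_{-1}=J_N=0$ in that chain. With $\Theta=\sum_j(\frac12-\frac jN)h_j$ we get
$$
P\Theta=-J/N+\tfrac\gamma2\big(|p_0|^2-|p_N|^2\big).
$$
When the baths are at $T\pm\delta/2$, the density $f$ relative to $\mu$ solves
$$
\partial_sf+Pf=\tfrac{\gamma\delta}2(\Delta_{p_0}^*-\Delta_{p_N}^*)f,\qquad\hbox{where }\ \Delta_{p_i}^*1=(|p_i|^2-dT)/T^2 .
$$
Local equilibrium with a linear profile has density $1+\delta\Theta/T^2$ to first order. Writing $f=1+\delta(\Theta/T^2+u)$ and linearizing in $\delta$, we find
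$$
\partial_su+Pu=J/(NT^2),\qquad u|_{s=0}=0.
$$
The average of $u$ with the weight $t^{-1}e^{-s/t}ds$ is therefore $\psi/(NT^2)$. This gives the interpretation stated after (\ref{kappa}). The proofs below use only the definition (\ref{kappa}).

\medskip
Pairing $(t^{-1}+P)\psi=J$ with $1$ and with $\psi$, we obtain $\la\psi\ra=0$ and
\begin{equation}\label{energy}
t^{-1}\|\psi\|^2+\gamma T\sum_i\|\partial_{p_i}\psi\|^2=NT^2\kappa_N(t).
\end{equation}
Now let $g\in{\cal A}$ and suppose that
\begin{equation}\label{dec}
Xg=R+p_0\cdot K_0+p_N\cdot K_N,
\end{equation}
with $R$ and the components of $K_i$ in ${\cal A}$. Put $\widetilde R=R+T\sum_i{\rm div}_{p_i}K_i$. Pairing the equation with $g$ and using (\ref{ibp}), we get
$$
\la J,g\ra=t^{-1}\la\psi,g\ra-\la\psi,\widetilde R\ra+T\sum_i\la\partial_{p_i}\psi,\gamma\partial_{p_i}g-K_i\ra .
$$
Together with (\ref{energy}), this proves the estimate we need.

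\begin{prop}\label{apriori}
If $g$ satisfies {\rm(\ref{dec})}, then
\begin{equation}\label{ap}
\begin{split}
|\la J,g\ra|\le{}&\|\psi\|\Big(t^{-1}(\Var g)^{1/2}+(\Var\widetilde R)^{1/2}\Big)\\
&+C\big(N\kappa_N(t)\big)^{1/2}\sum_i\big(\|K_i\|+\|\partial_{p_i}g\|\big),
\end{split}
\end{equation}
and $\|\psi\|^2\le tNT^2\kappa_N(t)$. For the periodic chain the same holds with $\widetilde R=Xg$, with $\kappa_N^{\rm per}$ in place of $\kappa_N$, and without the second line.
\end{prop}

\section{Transverse waves and heat conduction for central forces}

We now work under the assumptions of Theorem \ref{main}. All the variances will be estimated by the following lemma.

\begin{lemma}\label{var}
Let $n\le3$, $1\le W\le N$, and $Y=\sum a_{j_1\dots j_n}f^1_{j_1}\cdots f^n_{j_n}$, where $|a|\le1$ and each $f^l_j$ is a component of $\rho_j$, $p_j$ or $F_j$.

{\rm(a)} If all the indices lie in one interval of length $\O(W)$, then $\|Y\|^2=\O(W^n)$.

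{\rm(b)} If in each term the indices are within distance $\O(W)$ of one another, then $\Var Y=\O(NW^{n-1})$.
\end{lemma}

\begin{proof}
Different sites are independent and the factors are centered. A term in the expansion of $\la Y^2\ra$ thus vanishes unless each index occurs at least twice. This leaves $\O(W^n)$ bounded terms and proves (a). For (b), split $Y$ according to $j_1$ into $\O(N/W)$ sums of type (a). Each of them is independent of all but $\O(1)$ of the others.
\end{proof}

By symmetry $\la r_j\ra=\ell{\bf e}$. The length $\ell$ vanishes at $\tau=0$ and has derivative $\Var({\bf e}\cdot r_j)/T>0$ in $\tau$, so $\ell\ne0$. For $a,b\in\R^d$, let $a^\perp$ be the second component of $a$, and put
$$
a\wedge b=({\bf e}\cdot a)b^\perp-a^\perp({\bf e}\cdot b).
$$
Since the force is central, $0=r_j\wedge\nabla V(r_j)=(\rho_j+\ell{\bf e})\wedge(F_j+\tau{\bf e})$. In other words,
\begin{equation}\label{torque}
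F_j^\perp=\frac\tau\ell\,\rho_j^\perp-\frac1\ell\,\rho_j\wedge F_j .
\end{equation}
The first term on the right gives the equation of a vibrating string. We shall see that the second is, up to a small error, the time derivative of a local angular momentum.

Fix an even function $\varphi\in C_0^\infty((-1,1);[0,1])$, equal to $1$ on $[-\frac12,\frac12]$. For $W\ge1$ and $n\in\Z$ put
$$
\varphi_n=\varphi\Big(\frac{n-1/2}{W}\Big),\qquad \theta_n=\varphi_{n+1}-\varphi_n,\qquad \chi_n=\varphi\Big(\frac nW\Big)1_{n\ge0}.
$$
Then $\theta_{-n}=-\theta_n$, $\theta_n=\O(W^{-1})$ and $\theta_{n+1}-\theta_n=\O(W^{-2})$. With $a_{ijk}=\chi_{i-j}\theta_{k-j}$, our test function is
\begin{equation}\label{g}
g=g_0-\frac1\ell g_1,\qquad g_0=\sum_{j,k}\varphi_{k-j}\,p_j^\perp\rho_k^\perp,\qquad g_1=\sum_{i,j,k}a_{ijk}\,(\rho_j\wedge p_i)\,\rho_k^\perp .
\end{equation}

\medskip\noindent{\em The periodic chain.} Let $N\ge4W$. In (\ref{g}), $j$ runs over $\Z/N\Z$, and $k-j$ and $i-j$ run over $\Z$. We have
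\begin{equation}\label{motion}
X\rho_k=p_k-p_{k-1},\qquad Xp_j=F_{j+1}-F_j .
\end{equation}
Summation by parts, followed by (\ref{torque}) and the oddness of $\theta$, gives
\begin{equation}\label{Xg0}
Xg_0=\sum_{j,k}\theta_{k-j}\big(F_j^\perp\rho_k^\perp-p_j^\perp p_k^\perp\big)=-\frac1\ell\sum_{j,k}\theta_{k-j}(\rho_j\wedge F_j)\rho_k^\perp .
\end{equation}
In the same way,
\begin{eqnarray*}
Xg_1&=&\sum(a_{ijk}-a_{i,j+1,k})(p_j\wedge p_i)\rho_k^\perp+\sum(a_{i-1,j,k}-a_{ijk})(\rho_j\wedge F_i)\rho_k^\perp\\
&&+\sum(a_{ijk}-a_{i,j,k+1})(\rho_j\wedge p_i)p_k^\perp .
\end{eqnarray*}
All the coefficients here are $\O(W^{-2})$, except those with $i=j$ in the first two sums. In the first sum these terms vanish, since $p_j\wedge p_j=0$. In the second they add up to $-\sum\theta_{k-j}(\rho_j\wedge F_j)\rho_k^\perp$, and so cancel (\ref{Xg0}) in $Xg$. Thus $Xg=R$, where $R$ is a cubic sum as in Lemma \ref{var}(b) with coefficients $\O(W^{-2})$. The lemma gives
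\begin{equation}\label{varg}
\Var g=\O(NW),\qquad \Var R=\O(N/W^2).
\end{equation}

By (\ref{ibp}), $\la J_l\,p_j^\perp\rho_k^\perp\ra$ equals $-T^2$ if $(j,k)=(l,l+1)$, and vanishes otherwise. The expectation $\la J_l(\rho_j\wedge p_i)\rho_k^\perp\ra$ vanishes unless $j=k=l+1$, and then $a_{ijk}=0$ because $\theta_0=0$. Since $\varphi_1=1$,
\begin{equation}\label{overlap}
\la J,g\ra=-NT^2 .
\end{equation}

\medskip\noindent{\em The chain with baths.} Let $1\le W\le N$. Set $p_j=0$ for $j\notin[0,N]$ and $\rho_k=F_k=0$ for $k\notin[1,N]$, and sum over all integers in (\ref{g}). Then (\ref{torque}) holds for all $j$, and so does the second equation in (\ref{motion}). The first becomes
$$
X\rho_k=p_k-p_{k-1}-1_{k=0}\,p_0+1_{k=N+1}\,p_N .
$$
The computation above now gives (\ref{dec}), and (\ref{varg}), (\ref{overlap}) remain true.

Each component of $K_i$ or $\partial_{p_i}g$ is the sum of a linear form with coefficients $\O(1)$ and a quadratic form with coefficients $\O(W^{-1})$, in variables within distance $\O(W)$ of the end $i$. Hence ${\rm div}_{p_i}K_i$ is a constant plus a linear form with coefficients $\O(W^{-1})$. By Lemma \ref{var}(a), its variance is $\O(W^{-1})=\O(N/W^2)$. We have obtained the following.

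\begin{prop}\label{test}
In both cases, $\la J,g\ra=-NT^2$, $\Var g=\O(NW)$ and $\Var\widetilde R=\O(N/W^2)$. For the chain with baths, $\|K_i\|^2+\|\partial_{p_i}g\|^2=\O(W)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
For the periodic chain, Propositions \ref{apriori} and \ref{test} give
$$
1\le C\kappa_N^{\rm per}(t)\Big(\frac Wt+\frac t{W^2}\Big),
$$
and $W=t^{2/3}$ yields (\ref{m1}). For the chain with baths they give
$$
1\le C\kappa_N(t)\Big(\frac Wt+\frac WN+\frac t{W^2}\Big),\qquad1\le W\le N.
$$
The choice $W^3=t\min(t,N)$ proves (\ref{m2}) for $t\le N^2$.

Let now $t\ge N$. We first apply Proposition \ref{apriori} to
$$
g'=\Big(\sum_j{\bf e}\cdot p_j\Big)\Big(\sum_k{\bf e}\cdot\rho_k\Big).
$$
We have $Xg'={\bf e}\cdot(p_N-p_0)\sum_j{\bf e}\cdot p_j$, so that $\widetilde R=0$. Moreover
$$
\la J,g'\ra=-NT^2,\qquad \Var g'=\O(N^2),\qquad \|K_i\|^2+\|\partial_{p_i}g'\|^2=\O(N).
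$$
Hence
\begin{equation}\label{pos}
\kappa_N(t)\ge1/C,\qquad t\ge N,
\end{equation}
which also completes (\ref{m2}).

Finally we return to $g$, and keep $\|\psi\|$ in the term of (\ref{ap}) containing $\widetilde R$. This gives
$$
1\le C_0\Big(\kappa_N(t)\frac WN\Big)^{1/2}+C_0\,{\cal E}_N(t)^{1/2}\frac NW,\qquad 1\le W\le N.
$$
Put $W_0=2C_0N{\cal E}_N(t)^{1/2}$. Since $\|J\|^2=\O(N)$, we have $\kappa_N(t)\le CN{\cal E}_N(t)^{1/2}$. By (\ref{pos}) we may therefore enlarge $C_0$ so that $W_0\ge1$. If $W_0\le N$, the choice $W=W_0$ gives $\kappa_N(t)\ge{\cal E}_N(t)^{-1/2}/(8C_0^3)$. If $W_0>N$, then ${\cal E}_N(t)^{-1/2}<2C_0$, and (\ref{pos}) suffices. This proves (\ref{m3}).
\end{proof}

\remark The proof of (\ref{pos}) uses only (\ref{V}). The bound therefore holds for every $d\ge1$, every $\tau$, and every such potential, radial or not.

\section{The infinite chain and its sound mode}

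In the scalar chain there is no analogue of (\ref{torque}), and we shall build the test function from the dynamics instead. This requires a bound on the speed of propagation, of the type introduced in \cite{MPPT}. Call $f\in{\cal A}$ local if it depends on finitely many sites. For a finite interval $\Lambda\subset\Z$, let $f^\Lambda(t)$ be its evolution in the periodic chain formed by the sites of $\Lambda$. The next lemma holds for all $d$, and is proved at the end of the section.

\begin{lemma}\label{loc}
Let $f$ be local and $\eps,M>0$. There is $C$ such that
$$
\|f^\Lambda(t)-f^{\Lambda'}(t)\|\le CL^{-M}
$$
whenever $\Lambda,\Lambda'\supset[-L,L]$ and $L\ge(2+|t|)^{1+\eps}$.
\end{lemma}

Letting $\Lambda\uparrow\Z$, we obtain a solution of the infinite system which is stationary in space and time. Write $f_j$ for the translates of $f$. By independence, $\Cov(f_j(t),g)=\O(|j|^{-\infty})$ for $|j|\ge(2+|t|)^{1+\eps}$, and this also holds uniformly on finite rings. The correlation functions of the periodic chain therefore converge, and dominated convergence gives (\ref{GK}).

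We let ${\cal H}$ be the Hilbert space generated by the $f(t)$, with
$$
\lla f,g\rra=\sum_j\Cov(f_j,g),\qquad \tn f\tn^2=\lla f,f\rra.
$$
The dynamics is a strongly continuous unitary group on ${\cal H}$. For $k\in\R$ we define positive measures $m_f(k,\cdot)$ by
$$
\sum_je^{ikj}\Cov(f_j(t),f)=\int e^{i\omega t}m_f(k,d\omega).
$$
They are weak limits of the spectral measures of $\widehat f=N^{-1/2}\sum_je^{ikj}(f_j-\la f\ra)$ on the ring. The spectral measure of $f$ in ${\cal H}$ is $m_f=m_f(0,\cdot)$. In particular,
\begin{equation}\label{spec}
T^2\kappa(t)=\int\frac{t}{1+t^2\omega^2}\,m_{J_0}(d\omega).
\end{equation}

\medskip
From now on $d=1$, and $V$, $T$, $\tau$ are arbitrary subject to (\ref{V}). Let $\pi_j=A\rho_j+Bh_j$ be the orthogonal projection of $F_j$ on the span of $\rho_j$ and $h_j$, and put $\sigma_j=F_j-\pi_j$. By (\ref{ibp}), $\la F_j\rho_j\ra=T$ and $\la F_jh_j\ra=0$. Thus $AT=\la\pi_j^2\ra>0$, and we write $A=c^2$, where $c>0$ is the speed of sound. The viscosity cut off at time $t$ is
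$$
\nu(t)=\frac1T\int_0^\infty e^{-s/t}\lla\sigma_0(s),\sigma_0\rra\,ds .
$$
The limit of $T\nu(t)/t$ is the Drude weight $m_{\sigma_0}(\{0\})$ of the stress.

The right-moving sound mode is $u_j=cp_j-\pi_j$. From (\ref{motion}) and $Xh_j=J_{j-1}-J_j$ we get
\begin{equation}\label{sound}
Xu_j=I_{j-1}-I_j,\qquad I_j=cu_j+w_j-c(\pi_{j+1}-\pi_j),
\end{equation}
where $w_j=-c\sigma_{j+1}-BJ_j$. Put
$$
Q(s,k)=\int\frac{m_{w_0}(k,d\omega)}{1+s^2\omega^2}.
$$
This function is bounded, nonincreasing in $s$ and continuous in $k$, and
\begin{equation}\label{Q0}
Q(s,0)\le C\big(\kappa(s)+\nu(s)\big)/s .
\end{equation}
On the ring, (\ref{sound}) shows that $(X-ick)\widehat u$ is $\O(|k|)$ in $L^2$, and equals $ik\widehat w+\O(k^2)$. We combine this with the inequalities
$$
|e^{ix}-1|^2\le\frac{5x^2}{1+x^2},\qquad 1+s^2\omega^2\le2\big(1+s^2(\omega-ck)^2\big)(1+c^2s^2k^2),
$$
and let $N\to\infty$. For all $k\in\R$ and $s>0$ we find
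\begin{equation}\label{second}
\int(\omega-ck)^2m_{u_0}(k,d\omega)\le Ck^2,
\end{equation}
\begin{equation}\label{incr}
\int|e^{is(\omega-ck)}-1|^2m_{u_0}(k,d\omega)\le Cs^2k^2\big((1+s^2k^2)Q(s,k)+k^2\big).
\end{equation}

We observe the sound mode through a window of width $W$ moving at speed $c$. With $\varphi$ as in section 3, let
\begin{equation}\label{xi}
\xi(t)=W^{-1/2}\sum_j\varphi\Big(\frac{j-x-ct}W\Big)u_j(t).
\end{equation}
Here $x$ is uniformly distributed on $[0,1]$ and independent of the chain, and $E$ denotes the joint expectation. Then $\xi$ is a stationary process. With $\widehat\varphi(q)=\int e^{-iqy}\varphi(y)dy$, Plancherel's formula gives
\begin{equation}\label{cov}
E\,\xi(t)\xi(0)=\frac1{2\pi}\iint|\widehat\varphi(q)|^2e^{i(\omega-cq/W)t}\,m_{u_0}(q/W,d\omega)\,dq .
\end{equation}

Write $\xi(0)=\sum\epsilon_ju_j$, so that $\epsilon_j=\O(W^{-1/2})$. We have
$$
\la p_ju_j\ra=cT,\qquad\la F_ju_j\ra=-c^2T,\qquad\la\sigma_ju_j\ra=0,\qquad\la u_j^2\ra=2c^2T.
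$$
The expectations of $J_je^{i\xi(0)}$ and $\sigma_je^{i\xi(0)}$ factor over the sites. Expanding each factor by Taylor's formula, we get, uniformly in $j$ and $x$ as $W\to\infty$,
\begin{equation}\label{static}
\begin{split}
\la J_j\cos\xi(0)\ra&=-c^3T^2\,\Pi\,\epsilon_j^2+o(W^{-1}),\\
\la\sigma_j\cos\xi(0)\ra&=-\tfrac12\la\sigma_0u_0^2\ra\,\Pi\,\epsilon_j^2+o(W^{-1}),
\end{split}
\end{equation}
where $\Pi=\exp(-c^2T\|\varphi\|_{L^2}^2)$. Both left hand sides vanish for all but $\O(W)$ values of $j$.

\begin{prop}\label{cosine}
Let $f=\int_0^1\cos\xi(0)\,dx$. For $W$ large,
\begin{equation}\label{f1}
|\lla J_0,f\rra|\ge1/C,\qquad\tn f\tn^2\le CW .
\end{equation}
If $\eps>0$ is fixed and $0<s\le W^{1-\eps}$, then
\begin{equation}\label{f2}
\tn f(s)-f\tn^2\le\frac{Cs^2}W\Big(\int q^2(1+q^2)|\widehat\varphi(q)|^2Q(s,q/W)\,dq+W^{-2}\Big)+\O(W^{-\infty}).
\end{equation}
\end{prop}

\begin{proof}
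The first bound in (\ref{f1}) follows by summing (\ref{static}) over $j$. The second holds because $|f|\le1$ and $f$ depends on $\O(W)$ sites.

An observable and its translates are equal in ${\cal H}$. We may therefore shift the interval of integration in $f(s)$ by $cs$, and represent $f(s)-f$ by
$$
D=\int_0^1\big(\cos\xi(s)-\cos\xi(0)\big)\,dx.
$$
We have $\|D\|^2\le E(\xi(s)-\xi(0))^2$. By Lemma \ref{loc}, for $L\ge CW$ the variable $D$ is within $\O(L^{-\infty})$ of a function of the sites in $[-L,L]$. Hence $\Cov(D_j,D)=\O(|j|^{-\infty})$ for $|j|\ge C'W$, and
$$
\tn D\tn^2\le CW\,E(\xi(s)-\xi(0))^2+\O(W^{-\infty}).
$$
It remains to apply (\ref{cov}) and (\ref{incr}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{loc}]
We may take $L$ to be a large integer and $t\ge0$. Both evolutions preserve the product measure. On a unit time interval, a coordinate is bounded by its initial size plus the integral of the size of its derivative. Its supremum there thus has all moments bounded, uniformly in $\Lambda$.

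Fix $\eta>0$. Outside an event of probability $\O(L^{-\infty})$, it follows that $|r_j|,|p_j|\le L^\eta$ in both evolutions, for $|j|\le L$ and all times in $[0,t]$. Outside that event, let $\Delta_n(s)$ be the largest difference between the two evolutions over the sites $|j|\le n$. For $n<L$ the two systems have the same equations and initial data on these sites. So
$$
\Delta_n(s)\le K\int_0^s\Delta_{n+1}(s')\,ds',\qquad K=\O(L^{C\eta}).
$$
By iteration, $\Delta_n(t)\le CL^\eta(Kt)^{L-n}/(L-n)!$. For $\eta$ small, $Kt=o(L)$, and this is $\O(L^{-\infty})$ for fixed $n$. On the exceptional event we use the Cauchy--Schwarz inequality and the fourth moment of $f$.
\end{proof}

\section{Anomalous transport in the Fermi--Pasta--Ulam chain}

Let $a_\kappa$ be the infimum of the $a\ge0$ such that $\kappa(t)=\O(t^a)$ as $t\to\infty$, and define $a_\nu$ in the same way. Both lie in $[0,1]$, and normal transport would make both vanish.

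\begin{theo}\label{fpu}
Let $d=1$, let $V$ satisfy {\rm(\ref{V})}, and let $T>0$, $\tau\in\R$.

{\rm(i)} If $\nu(t)=o(t)$, then $\kappa(t)\to\infty$ as $t\to\infty$.

{\rm(ii)} With $a_*=\max(a_\kappa,a_\nu)$, we have
$$
a_\kappa\ge\frac{1-a_*}{3-a_*},\qquad\hbox{and consequently}\qquad a_*\ge2-\sqrt3>\frac14 .
$$
\end{theo}

Part (ii) is unconditional. The hypothesis of (i) holds if stretch, momentum and energy span the invariant vectors in ${\cal H}$. This is expected for non-integrable chains, but we cannot prove it for a general $V$.

The Green--Kubo integrals control $Q$ only at $k=0$. The following lemma extends this control to small $k$.

\begin{lemma}\label{bern}
Suppose that $Q(s,0)=\O(s^{-b})$ for some $b\in(0,1]$. Then for every $b'\in[0,b)$,
\begin{equation}\label{boot}
Q(s,k)\le C\big(s^{-b'}+|k|^{b'}\big),\qquad s\ge1,\ k\in\R .
\end{equation}
\end{lemma}

\begin{proof}
The estimate holds for $b'=0$. Assume it for some $b'<b$, fix $\eps>0$, and put $L=s^{1+\eps}$. We have
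$$
Q(s,k)=\frac1s\int_0^\infty e^{-t/s}\,{\rm Re}\sum_je^{ikj}\Cov(w_j(t),w_0)\,dt .
$$
Truncate to $t\le s^{1+\eps/2}$ and $|j|\le L$, and add a constant $\O(s^{-2})$. By Lemma \ref{loc}, this produces a trigonometric polynomial $\widetilde Q\ge0$ of degree at most $L$, with $\widetilde Q-Q(s,\cdot)=\O(s^{-2})$ uniformly.

By (\ref{boot}), $\widetilde Q(k)\le Cs^{-b'}(1+L^2k^2)$. The function
$$
Y(k)=\widetilde Q(k)\Big(\frac{\sin Lk}{Lk}\Big)^2
$$
is thus nonnegative and $\O(s^{-b'})$ on $\R$, and it is entire of exponential type at most $3L$. Bernstein's inequality \cite{Bo} states that $\sup_\R|Y'|\le\Omega\sup_\R|Y|$ for a bounded function of exponential type $\Omega$. Applying it twice, we get
$$
Y(k)\le Y(k)+Y(-k)\le2Y(0)+Cs^{-b'}L^2k^2.
$$
Therefore
$$
Q(s,k)\le C\big(s^{-b}+s^{2+2\eps-b'}k^2\big),\qquad|k|\le1/L .
$$

Let $0<|k|\le1$ and $s_k=|k|^{-2/(2+2\eps+b-b')}$. For $1\le s\le s_k$ we have $|k|\le1/L$, and the last bound gives $Q(s,k)\le Cs^{-b}$. For $s\ge s_k$, monotonicity gives $Q(s,k)\le Cs_k^{-b}$. So (\ref{boot}) holds with the exponent $2b/(2+2\eps+b-b')$. Since $2b/(2+b-b')>b'$ whenever $b'<b$, the supremum of the admissible exponents is $b$.
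\end{proof}

\begin{proof}[Proof of Theorem \ref{fpu}]
(i) If $m_{J_0}(\{0\})>0$, then $\kappa(t)\ge t/C$ by (\ref{spec}). Otherwise $\kappa(s)=o(s)$, and $Q(s,0)\to0$ by (\ref{Q0}). Given $\delta>0$, fix $s$ with $Q(s,0)<\delta^2$. With $f$ as in Proposition \ref{cosine}, put
$$
g=\frac1s\int_0^sf(s')\,ds',\qquad\hbox{so that}\qquad\dot g=\frac{f(s)-f}s.
$$
As $W\to\infty$, (\ref{f2}) gives $\tn g-f\tn\to0$. By dominated convergence it also gives $\tn\dot g\tn^2\le C\delta^2/W$ for $W$ large, with $C$ independent of $\delta$. By (\ref{f1}), (\ref{spec}) and the Cauchy--Schwarz inequality in the spectral representation,
$$
\frac1C\le\lla J_0,g\rra^2\le T^2\kappa(t)\Big(\frac{\tn g\tn^2}t+t\tn\dot g\tn^2\Big)\le C\kappa(t)\Big(\frac Wt+\frac{\delta^2t}W\Big).
$$
Taking $W=\delta t$, we get $\liminf\kappa(t)\ge1/(C\delta)$. As $\delta$ is arbitrary, (i) follows.

\medskip
(ii) Suppose that the first inequality fails. We can then choose $a\in(a_*,1)$ and $a'>a_\kappa$ with $a'<(1-a)/(3-a)$. By (\ref{Q0}) and Lemma \ref{bern}, (\ref{boot}) holds with $b'=1-a$. Put
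$$
s_0=W^{1-\eps},\qquad t=Ws_0^{(1-a)/2}.
$$
By (\ref{f2}),
$$
\tn f(s)-f\tn^2\le C\frac{(1+s)^{1+a}}W,\qquad0\le s\le s_0.
$$
For $s\ge s_0$, we divide $[0,s]$ into $\lceil s/s_0\rceil$ equal intervals and use the triangle inequality. This gives $\tn f(s)-f\tn^2\le CW(s/t)^2$. We also have, for $s\ge1$,
$$
m_f\big(|\omega|>1/s\big)\le\frac1{2s}\int_0^{2s}\tn f(s')-f\tn^2ds',\qquad m_{J_0}\big(|\omega|\le2/s\big)\le Cs^{a'-1},
$$
the second bound coming from (\ref{spec}).

Split $\lla J_0,f\rra$ according to the frequency, and apply the Cauchy--Schwarz inequality to each part. The region $|\omega|>1$ contributes $\O(W^{-1/2})$. A dyadic band $1/s<|\omega|\le2/s$ contributes
$$
\O\big(W^{(a+a'-1)/2}\big)\ \hbox{ if }s\le s_0,\qquad \O\big((Wt^{a'-1})^{1/2}\big)\ \hbox{ if }s_0\le s\le2t.
$$
The remaining region lies in $|\omega|\le1/t$, and by (\ref{f1}) it contributes $\O((Wt^{a'-1})^{1/2})$. Thus
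$$
\frac1C\le\big(W^{(a+a'-1)/2}+(Wt^{a'-1})^{1/2}\big)\log W .
$$
Our choice of $a'$ gives $a+a'<1$ and $(1-a')(3-a)/2>1$. For $\eps$ small, the right hand side therefore tends to $0$ as $W\to\infty$, a contradiction.

Finally, $a_*\ge(1-a_*)/(3-a_*)$ is equivalent to $a_*^2-4a_*+1\le0$.
\end{proof}

\remark There is an anharmonic scalar chain for which the viscosity can be bounded, namely $V(r)=r^{-2}$ on $r>0$, with $\tau<0$. Sections 4 and 5 apply to it once polynomial growth is understood in terms of $r$, $1/r$ and $p$. In the proof of Lemma \ref{loc} one then also requires $1/r_j\le L^\eta$.

Put $\ell=\la r_j\ra$. The function $p_j^2-\rho_jF_j$ is centered and equals $\ell F_j+2h_j+3\tau\rho_j$. It is orthogonal to $\rho_j$ and $h_j$ by (\ref{ibp}), so it equals $\ell\sigma_j$. On the ring, the virial $Y=\sum\chi_{i-j}\rho_jp_i$ satisfies
$$
XY=\sum_{i,j}(\chi_{i-j}-\chi_{i-j-1})(p_jp_i-\rho_jF_i)=\ell\sum_j\sigma_j+R' .
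$$
By Lemma \ref{var}, $\Var Y=\O(NW)$ and $\Var R'=\O(N/W)$. The spectral theorem then gives $\nu(t)\le C(W/t+t/W)$, and $W=t$ shows that $\nu$ is bounded. For this chain we thus have $\kappa(t)\to\infty$ and $a_\kappa\ge2-\sqrt3$ without further hypothesis.

\section{The width of the sound peak}

We finally consider the dynamical structure factor $m_{u_0}(k,d\omega)$ of the scalar chain. We measure the width of its peak by the mean deviation
$$
\Gamma(k)=\int|\omega-ck|\,m_{u_0}(k,d\omega).
$$
Ordinary damping, with a Lorentzian peak of width $k^2$, corresponds to $\Gamma(k)=\O(k^2\log(1/|k|))$. Nonlinear fluctuating hydrodynamics \cite{vB,Sp} predicts instead a width of order $|k|^{3/2}$, provided that
$$
G=\la\sigma_0\pi_0^2\ra+Bc^2T^2
$$
does not vanish. This static quantity is $T^2$ times the second derivative of the tension with respect to the length, at constant entropy. So $G\ne0$ is the genuine nonlinearity condition for the Euler equations.

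\begin{theo}\label{kpz}
Let $d=1$, let $V$ satisfy {\rm(\ref{V})}, and assume that $G\ne0$. Then for $W$ large,
\begin{equation}\label{avg}
\int(1+q^2)|\widehat\varphi(q)|^2\,\Gamma(q/W)\,dq\ge\frac1CW^{-3/2}.
\end{equation}
In particular, $\limsup_{k\to0}|k|^{-3/2}\Gamma(k)>0$.
\end{theo}

\begin{proof}
For a stationary process $Y$ with spectral measure $m$, put
$$
[Y]^2=\int|\omega|\,m(d\omega)=\frac1\pi\int_0^\infty E\big(Y(t)-Y(0)\big)^2\,\frac{dt}{t^2}.
$$
The second expression shows that $[\cos Y]\le[Y]$. Define $\zeta$ by (\ref{xi}) with $\varphi'$ in place of $\varphi$, and with the same $x$. The pair $(\xi,\zeta)$ is stationary, and the spectral theorem gives
\begin{equation}\label{half}
\big|E\,\dot\zeta(0)\cos\xi(0)\big|\le[\zeta]\,[\cos\xi]\le[\zeta]\,[\xi].
\end{equation}
By (\ref{cov}) and its analogue for $\zeta$, the right hand side is at most a constant times the integral in (\ref{avg}).

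The left hand side of (\ref{half}) is a static quantity. By (\ref{sound}) and summation by parts,
$$
\dot\zeta(0)=W^{-3/2}\sum_j\varphi''\Big(\frac{j-x}W\Big)w_j+\O(W^{-2})\quad\hbox{in }L^2 .
$$
Since $\la\sigma_0p_0^2\ra=-BT^2$, we have $\la\sigma_0u_0^2\ra=\la\sigma_0\pi_0^2\ra-Bc^2T^2$. So (\ref{static}) gives
$$
\la w_j\cos\xi(0)\ra=\tfrac12c\,G\,\Pi\,\epsilon_j^2+o(W^{-1}).
$$
Summing over $j$, we obtain
$$
W^{3/2}\,E\,\dot\zeta(0)\cos\xi(0)\longrightarrow\frac{cG\Pi}2\int\varphi''\varphi^2=-cG\Pi\int\varphi\,(\varphi')^2\ne0 .
$$
This proves (\ref{avg}).

By (\ref{second}), $\Gamma(k)\le C|k|$ for all $k$. If $\Gamma(k)=o(|k|^{3/2})$ as $k\to0$, dominated convergence would make the integral in (\ref{avg}) $o(W^{-3/2})$. The last assertion follows.
\end{proof}

\end{document}
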